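\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}

\title[The reduced stability threshold of projective spaces]
{On the reduced stability threshold of projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

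\begin{document}

\begin{abstract}
We determine the optimal coercivity constant of the K-energy modulo automorphisms on $\PP^n$, for every $n$. Equivalently, we extend Aubin's improved Moser--Trudinger inequality from the two-sphere to $\PP^n$ with the optimal exponent. Vanishing of the moment improves the exponent by exactly the factor $n/(n+1-H_{n+1})$, where $H_{n+1}$ is the harmonic number. The proof uses basis type divisors distributed among $n+1$ points.
\end{abstract}

\maketitle

\section*{Introduction}

This paper concerns the rate at which the Mabuchi K-energy of a K\"ahler--Einstein Fano manifold grows. When the automorphism group is finite, the optimal rate is $\delta-1$ by a theorem of K.~Zhang \cite{Zha24}, where $\delta$ is the stability threshold of \cite{FO18, BJ20}. In the presence of holomorphic vector fields one has $\delta=1$, and the K-energy is coercive only modulo automorphisms. This coercivity was conjectured by Tian \cite{Tia97} and established by Darvas and Rubinstein \cite{DR17}. Their proof does not determine the rate.

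For $\PP^1$ the answer is classical. Aubin \cite{Aub79} showed that the critical exponent in the Moser--Trudinger inequality doubles for measures on the two-sphere with center of mass at the origin. The sharp form of this inequality is due to Gui and Moradifam \cite{GM18}. More recently, Andreasson, Berman and Svensson \cite{ABS25} studied the optimal rate on Fano manifolds under the name \textit{analytic reduced stability threshold}. They conjectured that it is a limit of log canonical thresholds on GIT semistable loci of products, and they treated log Fano curves.

To our knowledge, the value of this threshold on $\PP^n$ has not been known for any $n\ge2$. An inequality of Berman \cite{Ber10} gives the lower bound $(n+2)/(n+1)$ (see Remark \ref{k1}), which is not optimal even for $n=1$. We compute the threshold in all dimensions.

\subsection*{Notation}

\begin{itemize}
\item $X=\PP^n$ over $\mathbb{C}$, $N=n+1$, and $H_N=1+\frac12+\dots+\frac1N$.

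\item $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$, and $\omega=dd^c\log|z|^2$ is the Fubini--Study form. The measure $\mu_0=\omega^n$ has mass one.

\item $\cH$ is the set of smooth functions $\varphi$ with $\omega_\varphi:=\omega+dd^c\varphi>0$, and
\[
E(\varphi):=\frac1N\sum_{j=0}^n\int_X\varphi\,\omega_\varphi^j\wedge\omega^{n-j}.
\]

\item The entropy of a probability measure $\mu=f\mu_0$ is $\Ent(\mu):=\int\log f\,d\mu$. It is $+\infty$ if $\mu$ has no density. The energy of $\mu$ is
\[
E^*(\mu):=\sup_{\varphi\in\cH}\Big(E(\varphi)-\int_X\varphi\,d\mu\Big).
\]
Since $E$ is concave, the supremum for $\mu=\omega_\varphi^n$ is attained at $\varphi$. Thus $E^*(\omega_\varphi^n)$ is Aubin's functional $(I-J)(\omega_\varphi)$.

\item The K-energy is $\cM(\omega_\varphi):=\Ent(\omega_\varphi^n)-N\cdot(I-J)(\omega_\varphi)$ (cf.\ \cite{Ber13}). The factor $N$ accounts for $-K_X=\mathcal{O}(N)$.

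\item $V_k:=H^0(X,\mathcal{O}(k))$. For $s\in V_k$ we write $|s|^2$ for the function $|s(z)|^2/|z|^{2k}$ on $X$.

\item $\lct_q(D)$ is the log canonical threshold of an effective $\mathbb{Q}$-divisor $D$ at a point $q$.
\end{itemize}

\begin{definition}
For a probability measure $\mu$ on $X$, consider the Hermitian matrix of trace one
\[
B(\mu):=\Big(\int_X\frac{z_a\bar z_b}{|z|^2}\,d\mu\Big)_{0\le a,b\le n}.
\]
We call $\mu$ \textit{balanced} if $B(\mu)=\frac1N\mathrm{Id}$, that is, if its moment for the action of $\mathrm{SU}(N)$ vanishes. The \textit{reduced stability threshold} $\gamma(\PP^n)$ is the supremum of the numbers $\gamma>0$ for which there is a constant $C$ such that
\[
\Ent(\mu)\ge\gamma N\cdot E^*(\mu)-C\qquad\text{for every balanced }\mu .
\]
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
For every $n\ge1$,
\[
\gamma(\PP^n)=\gamma_n:=\frac{n}{n+1-H_{n+1}}.
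\]
\end{theorem}

The first values are $2$, $12/7$, $36/23$, $240/163$, and $\gamma_n-1\sim(\log n)/n$ as $n\to\infty$. In terms of the K-energy, the theorem reads as follows.

\begin{corollary}[Optimal coercivity]\label{coercive}
For $0<\lambda<\gamma_n-1$ there is a constant $C$ such that
\[
\cM(\omega_\varphi)\ \ge\ \lambda N\inf_{g\in\SL_N(\mathbb{C})}(I-J)(g^*\omega_\varphi)-C
\qquad\text{for all }\varphi\in\cH .
\]
For $\lambda>\gamma_n-1$ there is no such constant.
\end{corollary}

We also obtain Aubin's inequality in its exponential form. For this it is enough that the measure does not concentrate near a hyperplane.

\begin{theorem}[Aubin's inequality on $\PP^n$]\label{aubin}
For $\beta>0$ and $\varphi\in\cH$, let $\mu_{\beta,\varphi}$ be the probability measure proportional to $e^{-\beta\varphi}\mu_0$.
\begin{enumerate}
\item[(i)] If $\beta<N\gamma_n$ and $\varepsilon>0$, then there is a constant $C$ such that
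\[
\int_Xe^{-\beta(\varphi-E(\varphi))}\,d\mu_0\le C
\]
for every $\varphi\in\cH$ with $B(\mu_{\beta,\varphi})\ge\varepsilon\,\mathrm{Id}$.
\item[(ii)] If $\beta>N\gamma_n$, then this integral is unbounded on the set of $\varphi\in\cH$ for which $\mu_{\beta,\varphi}$ is balanced.
\end{enumerate}
\end{theorem}

For $n\ge2$ we do not decide whether these inequalities hold at the critical value itself. We also do not treat the log canonical thresholds in the conjecture of \cite{ABS25}.

On the sphere, Aubin's improvement comes from the fact that a balanced measure charges two separated regions (cf.\ \cite{CL91}). On $\PP^n$ we use $n+1$ linearly independent points instead. In Section \ref{sec.basis} we cut a basis type divisor in the sense of Fujita and Odaka \cite{FO18} into $n+1$ pieces, each mildly singular at one of these points. In Section \ref{sec.quant} we deduce an integral inequality on $X^{n+1}$, following the quantization method of \cite{RTZ21, Zha24}. In Section \ref{sec.balanced} we apply this inequality to a determinantal coupling of $n+1$ copies of a balanced measure, and we show that the resulting constant is optimal. The last section treats the K-energy.

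\section{Basis type divisors at $n+1$ points}\label{sec.basis}

\subsection{A partition of the monomials}

Let
\[
\Sigma:=\{x\in\mathbb{R}_{\ge0}^{N}\mid x_0+\dots+x_n=1\},
\]
and let $dx$ be the Lebesgue measure on $\Sigma$ normalized to have mass one. We write $\max x$ for the largest coordinate of $x$, and we put
\[
b:=\frac1n\Big(1-\frac{H_N}{N}\Big)=\frac1{N\gamma_n}.
\]

\begin{lemma}\label{integral}
We have $\int_\Sigma(1-\max x)\,dx=nb$.
\end{lemma}

\begin{proof}
Let $y_0,\dots,y_n$ be independent exponential random variables of mean one, and let $S$ be their sum. The vector $y/S$ is uniformly distributed on $\Sigma$ and is independent of $S$. The mean of $S$ is $N$. The mean of $\max y$ is
\[
\int_0^\infty\big(1-(1-e^{-t})^N\big)\,dt=\int_0^1\frac{1-u^N}{1-u}\,du=H_N .
\]
Hence $\int_\Sigma\max x\,dx=H_N/N$.
\end{proof}

The monomials $z^m$ with $m\in\Sigma_k:=k\Sigma\cap\mathbb{Z}^N$ form a basis of $V_k$. Suppose that $k\ge2$ is prime to $N$, and set
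\[
M:=\dim V_k,\qquad P:=M/N .
\]
The group $\mathbb{Z}/N$ acts on $\Sigma_k$ by shifting the coordinates cyclically. This action is free, because the order of any stabilizer divides both $k$ and $N$. In each orbit choose one element $m$ with $m_0=\max m$, and let $\Lambda_0$ be the set of the chosen elements. Its shifts give a partition
\[
\Sigma_k=\Lambda_0\sqcup\dots\sqcup\Lambda_n,\qquad \#\Lambda_i=P,
\]
with $m_i=\max m$ for all $m\in\Lambda_i$. Define
\[
b_k:=\max_{i\ne a}\ \frac1{kP}\sum_{m\in\Lambda_i}m_a\ >0 .
\]

\begin{lemma}\label{limit}
We have $b_k\to b$ as $k\to\infty$ through the integers prime to $N$.
\end{lemma}

\begin{proof}
Let $C_i:=\{x\in\Sigma\mid x_i=\max x\}$. The set $\frac1k\Lambda_i$ is contained in $C_i$, and it contains every point of $\frac1k\Sigma_k$ in the interior of $C_i$. So $\frac1{kP}\sum_{m\in\Lambda_i}m_a$ converges to the mean of $x_a$ over $C_i$. By symmetry this mean is the same for all $a\ne i$. The sum of these $n$ means is the mean of $1-\max x$ over $C_i$, which equals $nb$ by symmetry and Lemma \ref{integral}.
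\end{proof}

\subsection{Log canonical thresholds}

We use the semicontinuity theorem of Demailly and Koll\'ar in the following form.

\begin{theorem}[{\cite[Main Theorem 0.2]{DK01}}]\label{DK}
Let $0\ne F\in V_d$, $q\in X$ and $0<c<\lct_q(\operatorname{div}F)$. Then there are a neighborhood $U$ of $q$ in $X$ and a neighborhood $W$ of $F$ in $V_d$ such that
\[
\sup_{G\in W}\int_U|G|^{-2c}\,d\mu_0<\infty .
\]
In particular, $G\mapsto\lct_q(\operatorname{div}G)$ is lower semicontinuous.
\end{theorem}

The next proposition is the algebraic input of the paper. Its proof degenerates sections to their initial terms, as Blum and Jonsson \cite{BJ20} do on toric varieties. A single such degeneration fixes all $n+1$ points at once.

\begin{proposition}\label{split}
Let $k\ge2$ be prime to $N$. Let $e_1,\dots,e_M$ be a basis of $V_k$, and let $q_0,\dots,q_n\in X$ be linearly independent points. Then there are a basis of the form
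\[
s_j=e_j+\sum_{l<j}c_{jl}e_l\qquad(1\le j\le M)
\]
and a partition $\{1,\dots,M\}=J_0\sqcup\dots\sqcup J_n$ with $\#J_i=P$, such that the $\mathbb{Q}$-divisors
\[
D_i:=\frac1{kP}\sum_{j\in J_i}\operatorname{div}s_j
\]
satisfy $\lct_{q_i}(D_i)\ge1/b_k$ for $0\le i\le n$.
\end{proposition}

\begin{proof}
Choose homogeneous coordinates in which $q_i$ is the $i$-th coordinate point. Choose $w\in\mathbb{Z}^N$ such that the weights $\langle w,m\rangle$, for $m\in\Sigma_k$, are pairwise distinct. The \emph{initial monomial} of a nonzero section is the monomial of least weight occurring in it.

We construct the $s_j$ by Gaussian elimination. Start from $e_j$. As long as its initial monomial equals that of some $s_l$ with $l<j$, subtract the multiple of $s_l$ which cancels this monomial. Each step raises the weight of the initial monomial, and the section never becomes zero. So the process stops, and we call the result $s_j$. The initial monomials $z^{m(j)}$ of the $s_j$ are distinct, so $j\mapsto m(j)$ is a bijection onto $\Sigma_k$. Put
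\[
J_i:=\{j\mid m(j)\in\Lambda_i\},\qquad F_i:=\prod_{j\in J_i}s_j,\qquad \nu^{(i)}:=\sum_{m\in\Lambda_i}m .
\]

The family
\[
F_{i,t}(z):=t^{-\langle w,\nu^{(i)}\rangle}F_i(t^{w_0}z_0,\dots,t^{w_n}z_n)
\]
is polynomial in $t$, and $F_{i,0}$ is a nonzero multiple of $z^{\nu^{(i)}}$. The diagonal torus fixes $q_i$, so $\lct_{q_i}(\operatorname{div}F_{i,t})$ is independent of $t\ne0$. By Theorem \ref{DK},
\[
\lct_{q_i}(\operatorname{div}F_i)\ \ge\ \lct_{q_i}(\operatorname{div}F_{i,0})
=\frac{1}{\max_{a\ne i}\nu^{(i)}_a}\ \ge\ \frac1{kPb_k}.
\qedhere
\]
\end{proof}

We record a valuative consequence, which is not needed later. Here $A_X(F)$ denotes the log discrepancy of $F$ and $L$ the hyperplane class.

\begin{corollary}
Let $\sigma\colon Y\to X$ be a birational morphism from a smooth projective variety, and let $G_0,\dots,G_n$ be distinct prime divisors on $Y$. Suppose that there are linearly independent points $q_i\in\sigma(G_i)$. Then
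\[
\frac1N\sum_{i=0}^nA_X(G_i)\ \ge\ N\gamma_n\int_0^\infty\vol\Big(\sigma^*L-x\sum_iG_i\Big)\,dx .
\]
Equality holds for the blowup of the $n+1$ coordinate points.
\end{corollary}

\begin{proof}
Filter $V_k$ by the function $v(s):=\min_i\ord_{G_i}(s)$. Take a compatible basis $e_j$ such that $t_j:=v(e_j)$ is nonincreasing, and apply Proposition \ref{split}. Then $v(s_j)\ge t_j$, so
\[
b_kA_X(G_i)\ge\ord_{G_i}(D_i)\ge\frac1{kP}\sum_{j\in J_i}t_j .
\]
Averaging over $i$ gives
\[
\frac{b_k}N\sum_iA_X(G_i)\ \ge\ \frac1{kM}\sum_jt_j
=\int_0^\infty\frac{\dim\{s\in V_k\mid v(s)\ge kx\}}{M}\,dx .
\]
The inequality follows from Lemma \ref{limit} and Fatou's lemma. For the coordinate points we have $A_X(G_i)=n$ and $v(z^m)=k-\max m$. So the integral equals $nb$ by Lemma \ref{integral}.
\end{proof}

\section{An integral inequality via quantization}\label{sec.quant}

Let $\Omega\subset X^N$ be the open set of linearly independent tuples $(p_0,\dots,p_n)$. The aim of this section is the following inequality.

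\begin{theorem}\label{multi}
Let $K\subset\Omega$ be compact and let $0<\beta<N\gamma_n$. Then there is a constant $C$ such that, for all $\varphi\in\cH$,
\[
\int_K\exp\Big(-\beta\sum_{i=0}^n\big(\varphi(p_i)-E(\varphi)\big)\Big)\,d\mu_0^{\otimes N}\le C .
\]
\end{theorem}

We first prove it for Bergman potentials of a fixed degree. Put $\ell:=k+N$, and for $\varphi\in\cH$ consider the Hermitian form
\[
Q_\varphi(s):=\int_X|s|^2e^{-\ell\varphi}\,d\mu_0\qquad(s\in V_k).
\]
Let $\mathcal{U}$ be the compact space of ordered $Q_0$-orthonormal bases of $V_k$.

\begin{lemma}\label{bergman}
Let $k\ge2$ be prime to $N$, let $0<\beta'<1/b_k$, and let $K\subset\Omega$ be compact. There is a constant $C$ with the following property. For every $(e_j)\in\mathcal{U}$ and all real numbers $t_1\ge\dots\ge t_M$ with $\sum_jt_j\ge0$, the function
\[
\psi:=\frac1k\log\sum_{j=1}^M\exp(t_j)\,|e_j|^2
\]
satisfies
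\[
\int_K\exp\Big(-\beta'\sum_i\psi(p_i)\Big)\,d\mu_0^{\otimes N}\le C .
\]
\end{lemma}

\begin{proof}
Fix $e^\circ\in\mathcal{U}$ and $q=(q_0,\dots,q_n)\in K$. Proposition \ref{split} provides coefficients $c_{jl}$ and a partition $(J_i)$. Keeping these data fixed, define for an arbitrary $e\in\mathcal{U}$
\[
s_j^e:=e_j+\sum_{l<j}c_{jl}e_l,\qquad F_i^e:=\prod_{j\in J_i}s_j^e .
\]
We have $t_l\ge t_j$ for $l<j$. So the Cauchy--Schwarz inequality gives
\[
\exp(t_j)|s_j^e|^2\le C_1\sum_{l\le j}\exp(t_l)|e_l|^2\le C_1\exp(k\psi),
\]
where $C_1$ depends only on the $c_{jl}$. Evaluate this at $p_i$ for $j\in J_i$, and multiply over all $i$ and $j$. Since $\sum_jt_j\ge0$, we get
\[
\prod_i|F_i^e(p_i)|^2\le C_1^M\exp\Big(kP\sum_i\psi(p_i)\Big).
\]
With $c:=\beta'/(kP)$, this means
\begin{equation}\label{pointwise}
\exp\Big(-\beta'\sum_i\psi(p_i)\Big)\le C_1^{cM}\prod_i|F_i^e(p_i)|^{-2c}.
\end{equation}

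By Proposition \ref{split} we have $c<\lct_{q_i}(\operatorname{div}F_i^{e^\circ})$. The sections $F_i^e$ depend continuously on $e$. By Theorem \ref{DK} there are therefore open neighborhoods $W$ of $e^\circ$ and $U_i$ of $q_i$ such that the integral of the right side of \eqref{pointwise} over $U_0\times\dots\times U_n$ is bounded for $e\in W$. This bound does not involve the $t_j$.

Finitely many of the sets $W\times U_0\times\dots\times U_n$ cover the compact space $\mathcal{U}\times K$. For a given $e$, the products $U_0\times\dots\times U_n$ belonging to those members with $e\in W$ cover $K$. Adding the finitely many bounds proves the lemma.
\end{proof}

To pass to arbitrary potentials we use the functional
\[
\cL_k(\varphi):=-\frac1{\ell\dim V_k}\log\det(Q_\varphi/Q_0).
\]
The following comparison is due to Berman. We recall how it follows from Berndtsson's theorem.

\begin{lemma}[\cite{Ber10}]\label{comparison}
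For all $k\ge0$ and $\varphi\in\cH$ we have $\cL_k(\varphi)\ge E(\varphi)$.
\end{lemma}

\begin{proof}
Let $(\varphi_t)_{0\le t\le1}$ be the weak geodesic from $0$ to $\varphi$. It is of class $C^1$, and $E$ is affine along it \cite{Che00}. By concavity of $E$ we have $tE(\varphi)=E(\varphi_t)\le\int\varphi_t\,d\mu_0$. Hence $E(\varphi)\le\int\dot\varphi_0\,d\mu_0$.

Identify $V_k$ with $H^0(X,K_X\otimes\mathcal{O}(\ell))$. Up to a constant factor, $Q_{\varphi_t}$ is then the natural $L^2$ norm defined by the metric on $\mathcal{O}(\ell)$ with weight $\ell(\log|z|^2+\varphi_t)$. This weight is jointly plurisubharmonic in $z$ and in a complex variable with real part $t$. By the positivity of direct images \cite{Brn09}, the function $t\mapsto\cL_k(\varphi_t)$ is convex. (One reduces to smooth weights by convolution in $t$ and over $\mathrm{SU}(N)$.)

For a $Q_0$-orthonormal basis $(e_j)$, the function $\sum_j|e_j|^2$ is invariant under $\mathrm{SU}(N)$, so it equals $\dim V_k$. Thus the derivative of $\cL_k(\varphi_t)$ at $t=0$ is $\int\dot\varphi_0\,d\mu_0$. Since $\cL_k(0)=0$, convexity gives $\cL_k(\varphi)\ge\int\dot\varphi_0\,d\mu_0$.
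\end{proof}

\begin{proof}[Proof of Theorem \ref{multi}]
We have $\beta<1/b$. By Lemma \ref{limit} we can fix $k\ge2$, prime to $N$ and so large that $\ell>\beta$ and
\[
\beta':=\frac{\beta k}{\ell-\beta}<\frac1{b_k}.
\]
Adding a constant to $\varphi$, we may assume $E(\varphi)=0$. Choose $(e_j)\in\mathcal{U}$ which is also $Q_\varphi$-orthogonal, with $Q_\varphi(e_j)=\exp(-t_j)$ and $t_1\ge\dots\ge t_M$. By Lemma \ref{comparison},
\[
\sum_jt_j=\ell M\cL_k(\varphi)\ge0 .
\]
The function $\psi$ of Lemma \ref{bergman} satisfies $\int_X\exp(k\psi-\ell\varphi)\,d\mu_0=M$.

Put $\theta:=\beta/\ell\in(0,1)$. Then
\[
-\beta\varphi=\theta\,(k\psi-\ell\varphi)+(1-\theta)(-\beta'\psi).
\]
H\"older's inequality gives
\[
\int_Ke^{-\beta\sum_i\varphi(p_i)}\,d\mu_0^{\otimes N}
\le M^{N\theta}\Big(\int_Ke^{-\beta'\sum_i\psi(p_i)}\,d\mu_0^{\otimes N}\Big)^{1-\theta}.
\]
By Lemma \ref{bergman}, the right side is bounded independently of $\varphi$.
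\end{proof}

\begin{remark}\label{k1}
Take $k=1$ in Lemma \ref{comparison}, so that $\ell=n+2$. If $\mu_{\ell,\varphi}$ is balanced, then $Q_\varphi$ is a multiple of $Q_0$, and the lemma says that $\int e^{-\ell(\varphi-E(\varphi))}d\mu_0\le1$. This is the improvement by the factor $(n+2)/(n+1)$ mentioned in the introduction.
\end{remark}

\section{Balanced measures}\label{sec.balanced}

\subsection{The lower bound}

For $p=(p_0,\dots,p_n)\in X^N$ choose unit vectors $z^{(i)}\in\mathbb{C}^N$ representing the $p_i$, and set
\[
\Theta(p):=\big|\det(z^{(0)},\dots,z^{(n)})\big|^2\in[0,1].
\]
The function $\Theta$ is continuous and symmetric, and $\Omega=\{\Theta>0\}$.

\begin{lemma}\label{gram}
For every probability measure $\mu$ on $X$,
\[
\int_{X^N}\Theta\,d\mu^{\otimes N}=N!\,\det B(\mu).
\]
If $\mu$ is balanced, then for every $p_0\in X$,
\[
\int_{X^n}\Theta(p_0,\,\cdot\,)\,d\mu^{\otimes n}=\frac{n!}{N^n}.
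\]
\end{lemma}

\begin{proof}
The first formula follows by expanding the determinant and its conjugate and integrating term by term. For the second, a unitary change of coordinates preserves the hypothesis, so we may assume $p_0=[1:0:\dots:0]$. Then $\Theta$ is the squared modulus of the $n\times n$ minor formed by the last $n$ coordinates of $z^{(1)},\dots,z^{(n)}$. The same expansion gives $n!\det(B(\mu)_{ab})_{1\le a,b\le n}=n!/N^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{aubin} \textup{(i)}]
Let $\mu=\mu_{\beta,\varphi}$, $\eta:=N!\,\varepsilon^N/2$ and $K:=\{\Theta\ge\eta\}$. By Lemma \ref{gram} we have $\int\Theta\,d\mu^{\otimes N}\ge2\eta$. As $\Theta\le1$, it follows that $\mu^{\otimes N}(K)\ge\eta$. Hence
\[
\eta\Big(\int_Xe^{-\beta(\varphi-E(\varphi))}d\mu_0\Big)^N
\le\int_Ke^{-\beta\sum_i(\varphi(p_i)-E(\varphi))}\,d\mu_0^{\otimes N},
\]
and Theorem \ref{multi} applies.
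\end{proof}

For the entropy inequality we use a standard consequence of Jensen's inequality. If $\nu$ is a probability measure concentrated on a set $K$, with finite entropy relative to a probability measure $\nu_0$, then every bounded measurable function $g$ satisfies
\begin{equation}\label{jensen}
\int g\,d\nu\le\int\log\frac{d\nu}{d\nu_0}\,d\nu+\log\int_Ke^g\,d\nu_0 .
\end{equation}

\begin{proposition}\label{lower}
We have $\gamma(\PP^n)\ge\gamma_n$.
\end{proposition}

\begin{proof}
Fix $0<\beta<N\gamma_n$ and $0<\varepsilon<1/2$. The constants $C_i$ below depend only on $n$, $\beta$ and $\varepsilon$. Let $\mu=f\mu_0$ be balanced and of finite entropy, and let $\varphi\in\cH$ satisfy $\sup\varphi=0$. Note that $E(\varphi)\le0$.

Put $\kappa:=N^n/n!$ and $K:=\{\kappa\Theta\ge\varepsilon\}$. This is a compact subset of $\Omega$ which does not depend on $\mu$. By Lemma \ref{gram}, all marginals of $\kappa\Theta\,\mu^{\otimes N}$ equal $\mu$. Outside $K$ the factor $\kappa\Theta$ is less than $\varepsilon$. So the marginals of $\mathbf{1}_K\kappa\Theta\,\mu^{\otimes N}$ all equal $w\mu$, for a function $w$ on $X$ with
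\[
1-\varepsilon\le w\le1 .
\]
Let $a:=\int w\,d\mu\in[1-\varepsilon,1]$, and consider the probability measure
\[
\nu:=a^{-1}\mathbf{1}_K\,\kappa\Theta\,\mu^{\otimes N}.
\]
Since $f\log f\ge-1$, we have
\[
\int w\log f\,d\mu\le\int\max(\log f,0)\,d\mu\le\Ent(\mu)+1 .
\]
Therefore
\[
\int\log\frac{d\nu}{d\mu_0^{\otimes N}}\,d\nu
\le\log(2\kappa)+\frac Na\big(\Ent(\mu)+1\big).
\]

Apply \eqref{jensen} to $g(p)=\beta\sum_i(E(\varphi)-\varphi(p_i))$, and bound its last term by Theorem \ref{multi}. After multiplying by $a/N$ we obtain
\[
\beta\Big(aE(\varphi)+\int w\cdot(-\varphi)\,d\mu\Big)\le\Ent(\mu)+C_1 .
\]
Since $aE(\varphi)\ge E(\varphi)$ and $-\varphi\ge0$, this implies
\begin{equation}\label{almost}
E(\varphi)+(1-\varepsilon)\int(-\varphi)\,d\mu\le\frac1\beta\Ent(\mu)+C_2 .
\end{equation}

By \cite{Tia87} there is $\alpha>0$, depending only on $n$, such that $\int e^{-\alpha\varphi}d\mu_0$ is bounded over all $\varphi\in\cH$ with $\sup\varphi=0$. Hence \eqref{jensen} gives
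\[
\int(-\varphi)\,d\mu\le\frac1\alpha\Ent(\mu)+C_3 .
\]
Add $\varepsilon$ times this inequality to \eqref{almost}, and take the supremum over $\varphi$. The result is
\[
E^*(\mu)\le\Big(\frac1\beta+\frac\varepsilon\alpha\Big)\Ent(\mu)+C_4 .
\]
The coefficient can be made arbitrarily close to $1/(N\gamma_n)$, which proves the assertion.
\end{proof}

\subsection{The upper bound}

The extremal potentials concentrate equally at the $n+1$ coordinate points. To compute their energy we recall a standard toric formula.

Let $\psi\in\cH$ be invariant under the compact diagonal torus. Write $\log|z|^2+\psi=\Phi(y)$ with $y_a=\log|z_a|^2$, and set
\[
u_\psi(x):=\sup_{y\in\mathbb{R}^N}\big(\langle x,y\rangle-\Phi(y)\big)\qquad(x\in\Sigma).
\]
This is a convex function. For $\psi=0$ it is $u_0(x)=\sum_ax_a\log x_a\ge-\log N$. We have
\begin{equation}\label{toric}
E(\psi)=\int_\Sigma(u_0-u_\psi)\,dx .
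\end{equation}
Indeed, along the segment $s\psi$ the moment map $\nabla\Phi_s$ pushes $\omega_{s\psi}^n$ forward to $dx$, and it identifies $-\partial_su_{s\psi}$ with $\psi$. So both sides of \eqref{toric} have derivative $\int\psi\,\omega_{s\psi}^n$ with respect to $s$.

\begin{proof}[Proof of Theorem \ref{aubin} \textup{(ii)}]
Let $\beta>N\gamma_n=1/b$, and fix $k$ with $\beta(nb-1/k)>n$. For $T>0$ set
\[
\psi_T:=\frac1k\log\sum_{m\in\Sigma_k}e^{T(k-\max m)}\,|z^m|^2 .
\]
The form $k\omega_{\psi_T}$ is the pullback of a Fubini--Study form by a Veronese embedding, so $\psi_T\in\cH$. Moreover, $\psi_T$ is invariant under the compact diagonal torus and under permutations of the coordinates. Thus $B(\mu_{\beta,\psi_T})$ is a scalar matrix, that is, $\mu_{\beta,\psi_T}$ is balanced.

We first bound $E(\psi_T)$ from below. Keeping a single term of the sum shows that
\[
u_{\psi_T}(m/k)\le-T\big(1-\max(m/k)\big)\qquad(m\in\Sigma_k).
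\]
For $x\in\Sigma$, the point $kx$ lies in the polytope
\[
\Big\{y\ \Big|\ \sum_ay_a=k,\ \ \lfloor kx_a\rfloor\le y_a\le\lceil kx_a\rceil\text{ for all }a\Big\},
\]
whose vertices are integral. So $x$ is a convex combination of points $m/k$ with $m\in\Sigma_k$ and $\max(m/k)\le\max x+1/k$. By convexity,
\[
u_{\psi_T}(x)\le-T\big(1-\max x-1/k\big).
\]
Now \eqref{toric} and Lemma \ref{integral} give
\[
E(\psi_T)\ge T(nb-1/k)-\log N .
\]

Next consider the polydisc $\{|z_a/z_0|^2\le e^{-T}\text{ for }1\le a\le n\}$. Its $\mu_0$-measure is at least $c\,e^{-nT}$, where $c>0$ depends only on $n$. On it we have
\[
|z^m|^2\le e^{-T(k-m_0)}\le e^{-T(k-\max m)},
\]
and hence $\psi_T\le\frac1k\log\#\Sigma_k$. Consequently
\[
\log\int_Xe^{-\beta(\psi_T-E(\psi_T))}\,d\mu_0\ \ge\ T\big(\beta(nb-1/k)-n\big)-C,
\]
with $C$ independent of $T$. The right side tends to $+\infty$ as $T\to\infty$.
\end{proof}

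\begin{proof}[Proof of Theorem \ref{main}]
In view of Proposition \ref{lower}, only the inequality $\gamma(\PP^n)\le\gamma_n$ remains. Let $\beta>N\gamma_n$ and $\mu_T:=\mu_{\beta,\psi_T}$. These measures are balanced, smooth and positive. From the formula for their density,
\[
\Ent(\mu_T)=-\beta\int\psi_T\,d\mu_T-\log\int e^{-\beta\psi_T}d\mu_0 .
\]
Since $E^*(\mu_T)\ge E(\psi_T)-\int\psi_T\,d\mu_T$, we get
\begin{equation}\label{failure}
\beta E^*(\mu_T)-\Ent(\mu_T)\ \ge\ \log\int e^{-\beta(\psi_T-E(\psi_T))}d\mu_0\ \longrightarrow\ +\infty .
\end{equation}
Thus the defining inequality fails for every $\gamma=\beta/N>\gamma_n$.
\end{proof}

\section{Relation with the K-energy}

It remains to see that the balanced metrics are exactly the minimizers of $I-J$ in their orbits. This is the usual balancing argument (cf.\ \cite{BLY94}), which we include for completeness.

\begin{lemma}\label{balancing}
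The functional $I-J$ attains its minimum on every $\SL_N(\mathbb{C})$-orbit of K\"ahler forms in the class of $\omega$. A form $\omega_\varphi$ is a minimizer in its orbit if and only if $\omega_\varphi^n$ is balanced.
\end{lemma}

\begin{proof}
For $g\in\SL_N(\mathbb{C})$ put $\chi_g:=\log(|gz|^2/|z|^2)$. Then $g^*\mu_0=e^{-N\chi_g}\mu_0$. For $\mu=\omega_\varphi^n$ it follows that
\[
\Ent(g_*\mu)=\Ent(\mu)+N\int\chi_g\,d\mu .
\]
The K-energy is invariant under $\SL_N(\mathbb{C})$, because the Futaki invariant of $\PP^n$ vanishes. Hence
\[
(I-J)(g_*\omega_\varphi)=(I-J)(\omega_\varphi)+\int\chi_g\,d\mu .
\]

Let $v$ be a unit eigenvector for the largest eigenvalue of $g^*g$. Then
\[
\chi_g\ge\log\|g\|^2+\log\big(|\langle z,v\rangle|^2/|z|^2\big).
\]
Since $\mu$ has bounded density, $\int\chi_g\,d\mu\ge\log\|g\|^2-C$ with $C$ independent of $g$. So the minimum is attained.

For a traceless Hermitian matrix $A$, the derivative of $\int\chi_{\exp(sA)}d\mu$ at $s=0$ is $2\operatorname{tr}(A\,B(\mu))$. Therefore every minimizer is balanced. Conversely, let $\mu$ be balanced and let $g$ be arbitrary. Choose unitary coordinates in which $g^*g$ is diagonal with entries $e^{a_i}$, so that $\sum_ia_i=0$. Concavity of the logarithm gives $\chi_g\ge\sum_ia_i|z_i|^2/|z|^2$. The integral of the right side against $\mu$ is zero, so $\omega_\varphi$ is a minimizer.
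\end{proof}

\begin{proof}[Proof of Corollary \ref{coercive}]
Both sides of the asserted inequality are invariant under $\SL_N(\mathbb{C})$. By Lemma \ref{balancing}, it therefore holds for all $\varphi$ if and only if
\[
\Ent(\mu)\ge(1+\lambda)N\cdot E^*(\mu)-C
\]
for all balanced measures of the form $\mu=\omega_\varphi^n$. For $\lambda<\gamma_n-1$ such a constant exists by Proposition \ref{lower}. By Yau's theorem \cite{Yau78}, every smooth positive probability measure has the form $\omega_\varphi^n$. Hence for $\lambda>\gamma_n-1$ the inequality is violated by the measures $\mu_T$ of \eqref{failure}, taken with $\beta=(1+\lambda)N$.
\end{proof}

\end{document}
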